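\documentclass[oneside,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\DeclareMathOperator{\asdim}{asdim}
\DeclareMathOperator{\Cut}{Cut}
\DeclareMathOperator{\rk}{rk}
\newcommand{\In}{\mathrm{In}}
\newcommand{\Out}{\mathrm{Out}}

\title[Property (QT) with the optimal number of quasi-trees]{Croke--Kleiner admissible groups: Property (QT) with the optimal number of quasi-trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every Croke--Kleiner admissible group $G$ acts on a product of $\asdim G$ quasi-trees with quasi-isometrically embedded orbits. No CAT(0), flip, omnipotence or residual finiteness assumption is made, and the number of factors cannot be lowered. The main step is to prove the same statement for every hyperbolic group. As applications, all hyperbolic groups admit globally stable cylinders, and non-geometric graph manifold groups with boundary embed quasi-isometrically in a product of two trees.
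\end{abstract}
\maketitle

\section{Introduction}

The \emph{admissible groups} of Croke and Kleiner \cite{CK02} are an algebraic model for graph manifold groups. Such a group $G$ splits as a finite graph of groups with edge groups $\Z^2$, and each vertex group is a central extension
\[
1\to Z_v\cong\Z\to G_v\to H_v\to 1
\]
of a non-elementary hyperbolic group (see Definition~\ref{def:adm}). In this paper we determine how many quasi-trees are needed to realize the word metric of $G$ equivariantly.

\subsection{Proper actions on finite products of quasi-trees}
Following Bestvina, Bromberg and Fujiwara \cite{BBF}, a finitely generated group has \emph{property (QT)} if it acts isometrically on a finite product of quasi-trees and the orbital map is a quasi-isometric embedding. They proved this for mapping class groups and for residually finite hyperbolic groups.

Nguyen and Yang \cite[Theorem 1.1]{NY} proved (QT) for admissible groups which have a flip geometric action on a CAT(0) space and omnipotent quotients $H_v$. Han, Nguyen and Yang \cite{HNY} removed the flip assumption. The case of free $H_v$ also follows from \cite{HP,HRSS}. Tao \cite{Tao} then proved (QT) for all residually finite admissible groups, which is the most general earlier result that we know.

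For general $H_v$, these proofs separate quasi-axes in a finite index subgroup. The number of factors then depends on the index. Moreover, the method cannot reach all admissible groups, since there are torsion-free hyperbolic groups $H$ which are not residually finite \cite{OAI,ST}. Gluing two copies of $H\times \Z$ by a flip along a maximal $\Z^2$ gives an admissible group which is not residually finite.

Our main result has no hypothesis beyond admissibility.

\begin{thm}\label{thm:main}
Every admissible group $G$ acts isometrically on a product of $\asdim G$ quasi-trees so that the orbital map is a quasi-isometric embedding. A subgroup of index at most $2$ acts diagonally.
\end{thm}

\begin{rem}
A product of $k$ quasi-trees has asymptotic dimension at most $k$. Hence the number of factors is the least possible, even for embeddings which are not equivariant. If $d=\max_v\dim\partial H_v$, the number is $d+2$ when $d\ge1$. When $d=0$ it is $2$ or $3$, according to a criterion given in Section~\ref{sec:optimal}.
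\end{rem}

The main ingredient is the corresponding statement for hyperbolic groups. Recall that $\asdim H=\dim\partial H+1$ for an infinite hyperbolic group \cite{BL}.

\begin{thm}\label{thm:hyp}
Every infinite hyperbolic group $H$ acts diagonally on a product of $\dim\partial H+1$ quasi-trees so that the orbital map is a quasimedian quasi-isometric embedding.
\end{thm}

Here \emph{quasimedian} means that coarse centers of triangles are preserved in each factor up to bounded error. Buyalo, Dranishnikov and Schroeder \cite{BDS} embedded $H$ in a product of the same number of binary trees, without equivariance. Our quasi-trees are in general not locally finite.

Petyt, Spriano and Zalloum \cite[\S1]{PSZ} asked whether hyperbolic groups which are not residually finite have equivariant quasimedian quasi-isometric embeddings in finite products of quasi-trees. They proved that a hyperbolic group with such an embedding admits globally stable cylinders. Their theorem and Theorem~\ref{thm:hyp} together answer a question of Rips and Sela \cite{RS}.

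\begin{cor}
Every hyperbolic group admits globally stable cylinders.
\end{cor}

Hume and Sisto \cite{HS} embedded every graph manifold group in a product of three trees, and asked whether two trees suffice when the boundary is non-empty. The two-factor case of Theorem~\ref{thm:main} gives a positive answer.

\begin{cor}\label{cor:gm}
The fundamental group of a non-geometric graph manifold with non-empty boundary embeds quasi-isometrically in a product of two trees.
\end{cor}

\subsection{Outline of the proof}
We use neither projection complexes nor finite quotients. Suppose that a connected subgraph $W\ni1$ of a Cayley graph of $H$ meets every path whose endpoints are on opposite sides of $1$. Coning off all translates of $W$ gives a quasi-tree. It is therefore enough to find $\dim\partial H+1$ such \emph{walls} whose translates never run together for a long time.

We build each wall by repeating one separating set at the scales $L,2L,3L,\dots$, where different walls have different prime periods $L$. A long geodesic which follows all the walls in the same direction sees all the separating sets at a common time, by the Chinese remainder theorem. General position in $\partial H$ excludes this. To exclude geodesics which follow two walls in opposite directions, we show that the backward limit set of a generic wall is zero-dimensional. The use of self-similarity is in the spirit of \cite{BL}, and the general position argument is modeled on those used in topological dynamics \cite{Kul,Lin}.

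For an admissible group we assemble the resulting quasi-trees over the Bass--Serre tree. We borrow the two spaces attached to the bipartition of this tree from \cite{HS,NY}, special paths from \cite{Sis,NY}, and quasimorphisms on vertex groups from \cite{HRSS}. The new step is to turn the two spaces into quasi-trees by coning off \emph{vertical paths}. This produces $\max\{3,d+2\}$ factors. When $d=0$, either a cohomological obstruction forces $\asdim G=3$, or we can cone off fewer paths and dispense with the third factor.

\begin{ques}
Is there a group with property (QT) for which the least number of quasi-trees exceeds the least number of trees in a quasi-isometric embedding, even after passing to any finite index subgroup?
\end{ques}

\subsection*{Overview}
Section~\ref{sec:prelim} collects background. Theorem~\ref{thm:hyp} is proved, in a relative form, in Section~\ref{sec:hyp}. Section~\ref{sec:special} sets up special paths, and Section~\ref{sec:embed} constructs the quasi-trees for an admissible group. Theorem~\ref{thm:main} and Corollary~\ref{cor:gm} are proved in Section~\ref{sec:optimal}.

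\section{Preliminary}\label{sec:prelim}

We state the definition from \cite{CK02} in terms of the Bass--Serre tree.

\begin{defn}\label{def:adm}
Let $G$ be the fundamental group of a finite graph of groups with at least one edge, and let $T$ be the Bass--Serre tree. The group $G$ is \emph{admissible} if the following hold.
\begin{enumerate}
\item Each vertex stabilizer $G_v$ has infinite cyclic center $Z_v=\langle z_v\rangle$, the quotient $H_v=G_v/Z_v$ is non-elementary hyperbolic, and each edge stabilizer $G_e$ is isomorphic to $\Z^2$.
\item Distinct edges at a common vertex have non-commensurable stabilizers.
\item For each edge $e=[v,w]$, the subgroup $(Z_v\cap G_e)(Z_w\cap G_e)$ has finite index in $G_e$.
\end{enumerate}
\end{defn}

By (2), $Z_v$ fixes every edge at $v$. Thus for $e=[v,w]$ the group $Z_v\times Z_w$ has finite index in $G_e$. The groups $G_e/Z_v$, for $e$ at $v$, are pairwise non-commensurable two-ended subgroups of $H_v$.

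\medskip
{\bf Notations:} Edges of graphs have length one, and geodesics are parametrized by intervals of $\Z$. Products carry the $\ell^1$-metric. A set is \emph{$r$-connected} if any two of its points are joined in it by a sequence with consecutive distances at most $r$. A constant is \emph{uniform} if it depends only on the group and the auxiliary choices made for it. We write \emph{near} for ``within a uniform distance of''. We write $a\preceq b$ if $a\le Cb+C$ for a uniform $C$, and $a\sim b$ if $a\preceq b\preceq a$.

\subsection{Quasi-trees and cone-offs}
The following is a form of Manning's bottleneck criterion \cite[Theorem 4.6]{Man}.

\begin{lem}\label{lem:bottle}
Let $Y$ be a connected graph. Suppose that there is $\Delta$ such that any two vertices $x,y$ are joined by a path $\gamma_{xy}$ with the following property: every path from $x$ to $y$ passes within $\Delta$ of every vertex of $\gamma_{xy}$. Then $Y$ is a quasi-tree. Conversely, in a quasi-tree all geodesics have this property, for some $\Delta$.
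\end{lem}

\begin{proof}
Let $p$ lie on a geodesic from $x$ to $y$. The path $\gamma_{xy}$ stays within $\Delta$ of this geodesic, so it has equal or consecutive vertices within $\Delta$ of the parts before and after $p$. Thus it passes within $3\Delta+1$ of $p$. Every path from $x$ to $y$ then passes within $4\Delta+1$ of $p$, and Manning's criterion applies. The converse holds in trees, and hence in quasi-trees.
\end{proof}

The \emph{cone-off} of a graph along a family of connected subgraphs is obtained by joining any two vertices of the same member by an edge. A path in the cone-off can be \emph{expanded} to a path in the original graph, by replacing each new edge with a path in the corresponding member. In the cone-off, the expanded path lies within distance $1$ of the given one.

\subsection{Hyperbolic groups}
Let $\Gamma$ be a Cayley graph of an infinite hyperbolic group $H$. Write $|x|=d(1,x)$, and let $F_r$ be the ball of radius $r$ about $1$. We fix integers $\delta,\kappa\ge1$ with the following standard properties (see \cite{GH}).
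\begin{enumerate}
\item[(H1)] Geodesics from $o$ to $x$ and to $y$ are $\delta$-close at all times $t\le(x|y)_o$. Also $(x|z)_o\ge\min\{(x|y)_o,(y|z)_o\}-\delta$.
\item[(H2)] Let $\sigma$ be a geodesic and $\gamma$ a geodesic segment. Suppose that $\sigma(a)$ and $\sigma(b)$, with $a\le b$, are nearest points of $\sigma$ to the first and last vertices of $\gamma$. After translating the parameter of $\gamma$, we have $d(\sigma(t),\gamma(t))\le2\delta$ for all $t\in[a+\kappa,b-\kappa]$.
\end{enumerate}
The space $\overline H=H\cup\partial H$ is compact and metrizable, and $\partial H$ is finite-dimensional. Every infinite subgroup of $H$ contains an element of infinite order. If $\dim\partial H=0$, then $H$ acts properly and cocompactly on a locally finite tree.

\subsection{Dimension}
We use the following facts about a compact metrizable space $C$ (see \cite{HW}, in particular Theorem VI.1).
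\begin{enumerate}
\item[(D1)] If $\dim C\le k$, every continuous map $C\to\R^{k+1}$ is a uniform limit of continuous maps which omit $0$.
\item[(D2)] If $C$ is a finite union of totally disconnected compact sets, then $\dim C\le0$.
\end{enumerate}
The next lemma is well known.

\begin{lem}\label{lem:cohom}
Let $G$ act properly, cocompactly and isometrically on a contractible locally finite polyhedron $E$ with a length metric. If $H^k_c(E)\ne0$ for some coefficient ring, then $\asdim G\ge k$.
\end{lem}

\begin{proof}
Otherwise $E$ has a locally finite, uniformly bounded open cover whose nerve $\mathcal N$ has dimension less than $k$. A partition of unity gives a proper map $E\to\mathcal N$. Since $E$ is uniformly contractible, induction over skeleta gives a proper map $\mathcal N\to E$ and a bounded homotopy from the composition to the identity. So the identity of $H^k_c(E)$ factors through $H^k_c(\mathcal N)=0$.
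\end{proof}

Bestvina and Mess \cite[Corollaries 1.3, 1.4]{BM} proved that a contractible Rips complex of $H$ has $H_c^{k+1}(\,\cdot\,;\Z)\ne0$ for $k=\dim\partial H$. Multiplying this complex by $\R$, we get
\begin{equation}\label{eq:lower}
\asdim(H\times\Z)\ge\dim\partial H+2 .
\end{equation}

\section{Proper actions of hyperbolic groups on products of quasi-trees}\label{sec:hyp}

In this section $H$ is an infinite hyperbolic group and $n\ge\dim\partial H$. Fix finitely many elements of infinite order, possibly none. Let $\mathbb L$ be the set of all translates of bi-infinite geodesics joining the two fixed points of one of these elements. The members of $\mathbb L$ through a given vertex have only finitely many endpoints.

\begin{thm}\label{thm:rel}
There are $H$-invariant cone-offs $Y^0,\dots,Y^n$ of $\Gamma$ with the following properties.
\begin{enumerate}
\item Every path in $Y^c$ from $x$ to $y$ passes near every vertex of every $\Gamma$-geodesic from $x$ to $y$. In particular, $Y^c$ is a quasi-tree.
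\item $d_\Gamma(x,y)\preceq\sum_{c=0}^n d_{Y^c}(x,y)$ for all $x,y\in H$.
\item Each $\sigma\in\mathbb L$ has diameter $1$ in $Y^1,\dots,Y^n$. The nearest point projection of $\Gamma$ to $\sigma$ is uniformly Lipschitz as a map $Y^0\to(\sigma,d_\Gamma)$.
\end{enumerate}
\end{thm}

\subsection{Screens and walls}

\begin{defn}
A set $S\subset H$ is a \emph{screen} if it meets every path in $\Gamma$ which contains vertices $x,y$ with $(x|y)_1<2\delta$. Let $\Lambda(S)=\overline S\cap\partial H$.

For an integer $L\ge3\delta$, let $S_L$ be the set of vertices at distance $L$ from $1$ on geodesics from $1$ to $S$. An ordered pair $(x,y)$ is an \emph{$r$-step} for $(S,L)$ if there are $p\in H$ and $q\in pS_L$ with $d(x,p)\le r$ and $d(y,q)\le r$.

A \emph{spoke} is a geodesic $\gamma\colon[0,l]\to\Gamma$ with $\gamma(0)=1$ such that $(\gamma(jL),\gamma(jL+L))$ is a $3\delta$-step whenever $j\ge0$ and $(j+2)L\le l$. The \emph{wall} $W(S,L)$ is the union of all spokes.
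\end{defn}

Being a step is invariant under $H$. Initial segments of spokes are spokes, and every edge of $\Gamma$ is a translate of a spoke. The wall is connected and contains $1$.

\begin{lem}\label{lem:wall}
The wall $W(S,L)$ meets every path $\alpha$ from $x$ to $y$ with $(x|y)_1<2\delta$.
\end{lem}

\begin{proof}
We construct subpaths $\alpha=\alpha_0\supset\alpha_1\supset\cdots$ and vertices $p_j$ with $|p_j|=jL$ such that
\begin{enumerate}
\item[(a)] every geodesic from $1$ to a vertex of $\alpha_j$ has length at least $jL$ and is within $\delta$ of $p_j$ at time $jL$;
\item[(b)] $\alpha_j$ contains two vertices whose Gromov product at $p_j$ is less than $2\delta$.
\end{enumerate}
Start with $p_0=1$. Given $\alpha_j$ and $p_j$, property (b) provides a vertex $z_j\in\alpha_j\cap p_jS$. If $|z_j|<(j+2)L$, we stop.

Otherwise, let $p_{j+1}$ be the vertex at time $(j+1)L$ on a geodesic $[1,z_j]$. Let $q_j\in p_jS_L$ be the vertex at time $L$ on a geodesic $[p_j,z_j]$. By (a), and by (H1) applied at $z_j$, we have $d(p_{j+1},q_j)\le2\delta$.

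Some vertex $z$ of $\alpha_j$ satisfies $(z|z_j)_1<(j+1)L$. Indeed, otherwise any two vertices of $\alpha_j$ would have Gromov product at least $(j+1)L-\delta$ at $1$. Their product at $p_j$ would be at least $L-\delta\ge2\delta$, contrary to (b). Follow $\alpha_j$ from $z_j$ towards $z$. Let $z'$ be the last vertex before the product $(\,\cdot\,|z_j)_1$ first drops below $(j+1)L$, and let $\alpha_{j+1}$ be the subpath from $z_j$ to $z'$. Property (a) for $\alpha_{j+1}$ follows from (H1). It gives $d(z',p_{j+1})\le|z'|-(j+1)L+\delta$, and hence
\[
(z'|z_j)_{p_{j+1}}\le (z'|z_j)_1-(j+1)L+\delta/2<1+\delta/2<2\delta .
\]
This is (b).

Since $\alpha$ is finite and $|z_j|\ge jL$, the process stops at some $j$. Let $\gamma$ be a geodesic from $1$ to $z_j$. If $(i+2)L\le|z_j|$, then $i<j$, so $z_j\in\alpha_{i+1}\subset\alpha_i$. By (a), $d(\gamma(iL),p_i)\le\delta$ and $d(\gamma(iL+L),q_i)\le3\delta$. Thus $\gamma$ is a spoke, and $z_j\in\alpha\cap W(S,L)$.
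\end{proof}

\subsection{Guided geodesics}

\begin{defn}
A finite or infinite geodesic $\gamma$ is \emph{guided} by $(S,L)$ if there is a residue class modulo $L$, whose members we call \emph{ticks}, with the following property: $(\gamma(t),\gamma(t+L))$ is a $7\delta$-step for every tick $t$ such that $t$ and $t+L$ lie in the domain of $\gamma$.
\end{defn}

This notion depends on the direction of $\gamma$. It passes to subsegments, translates and pointwise limits. We also note:
\begin{enumerate}
\item[($*$)] If a geodesic segment is within $4\delta$ of a translate of a spoke at all corresponding times, then it is guided once its last $L$ edges are deleted.
\end{enumerate}

Put $F=F_{7\delta}$, and define two subsets of $\partial H$:
\begin{align*}
\Omega(S,L)&=\{\gamma(+\infty):\ \gamma\colon[0,\infty)\to\Gamma\text{ is geodesic},\ \gamma(0)=1,\ (1,\gamma(L))\text{ is a $7\delta$-step}\},\\
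P(S,L)&=\{\gamma(-\infty):\ \gamma\colon(-\infty,0]\to\Gamma\text{ is guided},\ \gamma(0)=1\}.
\end{align*}
The set $P(S,L)$ is compact, by local finiteness of $\Gamma$.

\begin{lem}\label{lem:future}
Suppose that $L_k\to\infty$, that $(1,y_k)$ is an $r$-step for $(S,L_k)$, and that $y_k\to\xi\in\partial H$. Then $\xi\in F_r\Lambda(S)$. Consequently, any neighborhood of $F\Lambda(S)$ contains $\Omega(S,L)$ for all large $L$.
\end{lem}

\begin{proof}
After passing to a subsequence, the point $p\in F_r$ in the definition of a step is independent of $k$. There are $s_k\in S$ with $(p^{-1}y_k|s_k)_1\ge L_k-r$. Hence $s_k\to p^{-1}\xi$, and $p^{-1}\xi\in\Lambda(S)$. The second statement follows by compactness: if $\gamma_k$ are rays from $1$ and $\gamma_k(+\infty)\to\xi$, then $\gamma_k(L_k)\to\xi$.
\end{proof}

The next lemma is what allows us to use $n+1$ factors rather than $2n+1$.

\begin{lem}\label{lem:past}
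Suppose that $\{h\in H:h\xi\in\Lambda(S)\}$ is finite for every $\xi\in\partial H$. Then $\dim P(S,L)\le0$ for all large $L$.
\end{lem}

\begin{proof}
Let $A_L$ be the set of $y\in H$ such that $(y,1)$, or equivalently $(1,y^{-1})$, is a $9\delta$-step for $(S,L)$.

\smallskip
{\bf Claim:} For large $L$, every $\delta$-connected subset of $A_L$ has diameter less than $L$.

Otherwise there are $L_k\to\infty$ and $\delta$-connected sets $C_k\subset A_{L_k}$ whose diameters tend to infinity. Choose $y_k\in C_k$, and pass to a subsequence so that $y_k^{-1}\to\xi\in\partial H$. The sets $y_k^{-1}C_k$ are $\delta$-connected and contain $1$. By local finiteness, there are infinitely many $h\in H$ each of which lies in $y_k^{-1}C_k$ for infinitely many $k$. For such $h$ and $k$, the pair $(1,h^{-1}y_k^{-1})$ is a $9\delta$-step for $(S,L_k)$. Lemma~\ref{lem:future} gives $h^{-1}\xi\in F_{9\delta}\Lambda(S)$. This happens for infinitely many $h$, contrary to the hypothesis. The claim is proved.

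\smallskip
Fix $L$ as in the claim. Let $P_0$ be the set of endpoints of rays $\beta$ from $1$ such that $(\beta(jL+L),\beta(jL))$ is a $7\delta$-step for all $j\ge0$. This set is compact, and $P(S,L)\subset F_LP_0$. By (D2) it suffices to show that $P_0$ is totally disconnected.

Suppose that a connected subset of $P_0$ contains two distinct points, represented by such rays $\beta$ and $\beta'$. Choose a multiple $t$ of $L$ with $d(\beta(t),\beta'(t))>\delta$. By (H1), rays from $1$ to sufficiently close boundary points are $\delta$-close up to time $t+L$. Connectedness therefore gives rays $\beta=\beta_0,\beta_1,\dots,\beta_k=\beta'$, as in the definition of $P_0$, such that consecutive ones are $\delta$-close up to that time.

Put $p=\beta_0(t)$, and let $m$ be the first index with $d(\beta_m(t),p)>\delta$. Then $d(\beta_i(t),p)\le2\delta$ for $0\le i\le m$. So the points $p^{-1}\beta_i(t+L)$, $0\le i\le m$, form a $\delta$-connected subset of $A_L$. By (H1), $(\beta_0(t+L)|\beta_m(t+L))_1<t$. Hence this subset has diameter greater than $2L$, contradicting the claim.
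\end{proof}

\subsection{Screens in general position}
Choose open sets $O_1,\dots,O_k\subset\overline H$ covering $\partial H$ such that $(x|y)_1\ge2\delta$ whenever $x,y\in O_i\cap H$. Let $\mathcal A$ be the set of continuous maps $f=(f_1,\dots,f_k)\colon\overline H\to\R^k$ such that $f_i<0$ outside $O_i$ and $\max_if_i>0$ on $\partial H$. This is a non-empty open subset of a Banach space.

For $f\in\mathcal A$, let $S(f)$ consist of the vertices $x$ such that either $\max_if_i(x)\le0$, or $f_i(x)>0\ge f_i(y)$ for some $i$ and some neighbor $y$ of $x$. Along a path which avoids $S(f)$, some $f_i$ is everywhere positive, so the path lies in $O_i$. Thus $S(f)$ is a screen. Moreover,
\[
\Lambda(S(f))\subset\mathcal Z(f):=\{\xi\in\partial H:\ f_i(\xi)=0\text{ for some }i\}.
\]

\begin{lem}\label{lem:generic}
There are $f^0,\dots,f^n\in\mathcal A$ such that
\begin{enumerate}
\item no $H$-orbit meets all of $\mathcal Z(f^0),\dots,\mathcal Z(f^n)$;
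\item $\mathcal Z(f^0)$ contains no fixed point of an element of infinite order;
\item $\{h:h\xi\in\mathcal Z(f^0)\}$ is finite for every $\xi\in\partial H$.
\end{enumerate}
\end{lem}

\begin{proof}
Write a point of the Baire space $\mathcal A^{n+1}$ as a family of real functions $(f_a)_{a\in I}$, where $I=\{0,\dots,n\}\times\{1,\dots,k\}$. Fix $a_0,\dots,a_n\in I$ and $h_0,\dots,h_n\in H$. The set of $\xi\in\partial H$ for which the $n+1$ pairs $(a_j,h_j\xi)$ are distinct is open. It is a countable union of compact sets $C$ such that the sets $\{a_j\}\times h_jC$ are pairwise disjoint.

For each such $C$, consider the condition that the map
\[
C\to\R^{n+1},\qquad \xi\mapsto\bigl(f_{a_0}(h_0\xi),\dots,f_{a_n}(h_n\xi)\bigr)
\]
omits $0$. It is an open condition. It is also dense. Indeed, (D1) gives an arbitrarily small perturbation of this map which omits $0$. By disjointness and the Tietze extension theorem, this perturbation comes from an equally small perturbation of the functions $f_a$.

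Non-vanishing at a given boundary point is also an open dense condition. By Baire's theorem, some family satisfies (2) and all of the countably many conditions above. For this family, each orbit contains at most $n$ zeros, when zeros of different functions $f_a$ are counted separately. This gives (1), and it shows that each orbit meets $\mathcal Z(f^0)$ in a finite set. By (2), points of $\mathcal Z(f^0)$ have finite stabilizers, and (3) follows.
\end{proof}

\begin{prop}\label{prop:choice}
There are screens $S^0,\dots,S^n$, integers $L_0,\dots,L_n\ge3\delta$ and a number $R$ with the following properties, where $c$-guided means guided by $(S^c,L_c)$.
\begin{enumerate}
\item No geodesic of length $R$ is, for every $c$, $c$-guided in one of its two directions.
\item No segment of length $R$ of a member of $\mathbb L$ is $0$-guided in either direction.
\end{enumerate}
\end{prop}

\begin{proof}
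Take $f^0,\dots,f^n$ from Lemma~\ref{lem:generic}. Let $N$ be the finite set of endpoints of members of $\mathbb L$ through $1$. The compact sets $F\mathcal Z(f^c)$ have empty intersection, and $F\mathcal Z(f^0)$ misses $N$. Choose open neighborhoods $U_c$ of these sets with
\[
U_0\cap\dots\cap U_n=\varnothing,\qquad U_0\cap N=\varnothing .
\]
Put $S^0=S(f^0)$. By Lemmas~\ref{lem:future} and~\ref{lem:past}, there is a prime $L_0\ge3\delta$ such that $\Omega(S^0,L_0)\subset U_0$ and $P=P(S^0,L_0)$ has dimension at most $0$.

The compact set $FP$ also has dimension at most $0$. For $c\ge1$, use (D1) and the Tietze theorem to perturb $f^c$ so that none of its coordinates vanishes on $FP$. A small perturbation preserves the open conditions $f^c\in\mathcal A$ and $F\mathcal Z(f^c)\subset U_c$. Since $F=F^{-1}$, we now have $F\mathcal Z(f^c)\subset U_c\setminus P$. Put $S^c=S(f^c)$. By Lemma~\ref{lem:future} we can choose primes $L_1,\dots,L_n\ge3\delta$, distinct from each other and from $L_0$, with
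\[
\Omega(S^c,L_c)\subset U_c\setminus P\qquad(1\le c\le n).
\]

A $0$-guided segment of length $2L_0$ contains a step. If it lay in a member of $\mathbb L$, translating the start of this step to $1$ would give a point of $N\cap\Omega(S^0,L_0)=\varnothing$. This proves (2) for $R\ge2L_0$.

Suppose that (1) fails for every $R$. Translating midpoints to $1$ and passing to a limit, we obtain a bi-infinite geodesic $\gamma$ which, for every $c$, is $c$-guided in one of its directions. Orient $\gamma$ so that it is $0$-guided.

If the reverse of $\gamma$ is $c$-guided for some $c\ge1$, then $(\gamma(t),\gamma(t-L_c))$ is a $7\delta$-step for $(S^c,L_c)$ for some $t$. The point $\gamma(t)^{-1}\gamma(-\infty)$ then lies in $\Omega(S^c,L_c)\cap P$, which is empty. Hence $\gamma$ itself is $c$-guided for every $c$. By the Chinese remainder theorem, some $t$ is a tick for all $c$. Then $\gamma(t)^{-1}\gamma(+\infty)\in U_0\cap\dots\cap U_n$, a contradiction.
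\end{proof}

\subsection{Construction of the quasi-trees}

\begin{proof}[Proof of Theorem~\ref{thm:rel}]
Let $W^c=W(S^c,L_c)$ and $L=\max_cL_c$. Define $Y^0$ to be the cone-off of $\Gamma$ along the translates of $W^0$. For $c\ge1$, define $Y^c$ to be the cone-off along the translates of $W^c$ and the members of $\mathbb L$.

(1) Let $p$ lie on a $\Gamma$-geodesic from $x$ to $y$, so that $(x|y)_p=0$. By Lemma~\ref{lem:wall}, the expansion of any $Y^c$-path from $x$ to $y$ meets $pW^c$, which contains $p$. So the path passes within $Y^c$-distance $2$ of $p$. By Lemma~\ref{lem:bottle}, $Y^c$ is a quasi-tree.

(3) The first statement holds by definition. Let $\sigma\in\mathbb L$. By (H2), ($*$) and Proposition~\ref{prop:choice}(2), the endpoints of a translate of a spoke of $W^0$ project to points of $\sigma$ at distance at most $R+L+2\kappa$. The ends of an edge of $Y^0$ are joined by two such translates, so the projection is uniformly Lipschitz.

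(2) Let $\sigma$ be a $\Gamma$-geodesic from $x$ to $y\ne x$. For each $c$, a $Y^c$-geodesic gives a concatenation of at most $2d_{Y^c}(x,y)$ geodesics of $\Gamma$ from $x$ to $y$, which we call $c$-pieces. Up to orientation, a $c$-piece is a translate of a spoke of $W^c$ or, if $c\ge1$, a segment of a member of $\mathbb L$. Project the endpoints of all pieces to $\sigma$. The projections divide $\sigma$ into at most $2\sum_cd_{Y^c}(x,y)$ intervals.

Let $J$ be one of these intervals, with $\kappa$ edges deleted at each end. By (H2), for each $c$ some $c$-piece, suitably oriented and parametrized, is $2\delta$-close to $J$ at all times in $J$. If one of these pieces lies in a member of $\mathbb L$, then it is $4\delta$-close to the $0$-piece at those times. In this case $J$ has length at most $R+L$, by ($*$) and Proposition~\ref{prop:choice}(2). Otherwise, delete $L$ more edges at each end of $J$. By ($*$), what remains is $c$-guided in some direction for every $c$. So $J$ has length at most $R+2L$, by Proposition~\ref{prop:choice}(1). Therefore
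\[
d_\Gamma(x,y)\le2(R+2L+2\kappa)\sum_{c=0}^nd_{Y^c}(x,y).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hyp}]
Apply Theorem~\ref{thm:rel} with $n=\dim\partial H$ and $\mathbb L=\varnothing$. The diagonal map $H\to\prod_cY^c$ is equivariant and Lipschitz. By (2) it is a quasi-isometric embedding. By (1), a vertex near all three sides of a geodesic triangle in $\Gamma$ is near all three sides of any geodesic triangle in $Y^c$ with the same corners. So the map is quasimedian.
\end{proof}

\section{Special paths in admissible groups}\label{sec:special}

From now on $G$ is an admissible group with Bass--Serre tree $T$.

\subsection{A tree of spaces}
Choose representatives $v_1,\dots,v_s$ of the vertex orbits of $T$. We construct a graph $X$ with vertex set $G\times\{1,\dots,s\}$. Put $\rho(g,i)=gv_i$ and $X_v=\rho^{-1}(v)$. Then $G_v$ acts freely and transitively on $X_v$. Add edges equivariantly so that each $X_v$ is a locally finite Cayley graph of $G_v$.

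For one edge $[v,w]$ in each edge orbit of $T$, also add the $G$-orbit of one edge from $X_v$ to $X_w$. We call the added edges over an edge $e$ of $T$ the \emph{$e$-rungs}. Their endpoints in $X_v$ form a $G_e$-orbit $X_{v,e}$. For $x\in X_{v,e}$, let $x^e$ be the other end of the $e$-rung at $x$. The graph $X$ is connected, and $G$ acts on it properly and cocompactly.

The quotient $\Gamma_v=Z_v\backslash X_v$ is a Cayley graph of $H_v$. We write $\bar x$ for the image of $x$ in $\Gamma_v$, and $\ell_{v,e}$ for the image of $X_{v,e}$. Each \emph{line} $\ell_{v,e}$ is an orbit of $G_e/Z_v$, so it is at uniformly bounded Hausdorff distance from a bi-infinite geodesic. The lines in $\Gamma_v$ form a locally finite family with finitely many orbits, and distinct edges give lines with no common endpoint. Hence distinct lines have uniformly bounded nearest point projections to each other.

\subsection{Height functions}
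The following construction is from \cite[\S4]{HRSS}. We recall the argument.

\begin{lem}\label{lem:qm}
There is a $G$-equivariant family of homogeneous quasimorphisms $\varphi_v\colon G_v\to\R$ such that $\varphi_v(z_v)=1$ and $\varphi_v(Z_w)=0$ for every neighbor $w$ of $v$.
\end{lem}

\begin{proof}
Every central extension of a hyperbolic group by $\Z$ is defined by a bounded cocycle \cite{NR}. This gives a homogeneous quasimorphism $\psi$ on $G_v$ with $\psi(z_v)=1$. Let $e_i=[v,w_i]$ represent the $G_v$-orbits of edges at $v$. There are homomorphisms $\theta_i\colon G_{e_i}/Z_v\to\R$ which agree with $\psi$ on $Z_{w_i}$.

By Definition~\ref{def:adm}(2), the two-ended groups $G_{e_i}/Z_v$ form an almost malnormal family. So $H_v$ is hyperbolic relative to them \cite[Theorem 7.11]{Bow}. Homogeneous quasimorphisms on such a family extend simultaneously to a homogeneous quasimorphism on the whole group \cite[Theorem 4.2]{HO}. Let $\theta$ extend the $\theta_i$, and let $\varphi_v$ be $\psi$ minus the pullback of $\theta$. Homogeneous quasimorphisms are invariant under conjugation. Hence $\varphi_v$ vanishes on all $Z_w$, and it can be transported along the orbit of $v$, together with $z_v$.
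\end{proof}

Choose base points $o_v\in X_v$ and define the \emph{height} by $h_v(go_v)=\varphi_v(g)$. Then $h_v(gx)-h_v(x)$ equals $\varphi_v(g)$ up to a uniform error.

\begin{lem}\label{lem:coords}
Let $e=[v,w]$ be an edge of $T$.
\begin{enumerate}
\item The map $x\mapsto(\bar x,h_v(x))$ is a uniform quasi-isometry $X_v\to\Gamma_v\times\R$.
\item For $x,y\in X_{v,e}$, we have $d_{\Gamma_v}(\bar x,\bar y)\sim|h_w(x^e)-h_w(y^e)|$.
\item For $p\in\ell_{v,e}$ and $q\in\ell_{w,e}$, there is $x\in X_{v,e}$ with $\bar x=p$ and $\overline{x^e}$ near $q$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The map is Lipschitz. It is coarsely onto because $h_v(z_v^kx)=h_v(x)+k$. Lift a geodesic from $\bar x$ to $\bar y$ to a path from $x$ to some $z_v^ky$. Then $|k|\preceq d_{\Gamma_v}(\bar x,\bar y)+|h_v(x)-h_v(y)|$, and $d_{X_v}(y,z_v^ky)\preceq|k|$.

(2) On the abelian group $G_e$, the function $\varphi_w$ is a homomorphism. It factors through a non-zero homomorphism from the two-ended group $G_e/Z_v$ to $\R$, and such a homomorphism is a quasi-isometry.

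(3) Choose $x$ with $\bar x=p$, and move it by $Z_v$. This fixes $\bar x$, and $Z_v$ acts on $\ell_{w,e}$ with finitely many orbits.
\end{proof}

\subsection{Special paths}
Let $x,y\in X$. Let $u_0,\dots,u_m$ be the geodesic in $T$ from $\rho(x)$ to $\rho(y)$, with edges $e_i=[u_{i-1},u_i]$. Define subsets of $X_{u_i}$ by
\[
\In_0=\{x\},\qquad \In_i=X_{u_i,e_i}\ \ (i>0),\qquad \Out_i=X_{u_i,e_{i+1}}\ \ (i<m),\qquad \Out_m=\{y\}.
\]

\begin{defn}\label{def:special}
A \emph{special path} from $x$ to $y$ is a sequence of \emph{corners} $a_0,b_0,\dots,a_m,b_m$, with $a_i\in\In_i$ and $b_i\in\Out_i$, such that
\begin{enumerate}
\item $b_{i-1}$ and $a_i$ are joined by a rung;
\item for all $a\in\In_i$ and $b\in\Out_i$, every geodesic in $\Gamma_{u_i}$ from $\bar a$ to $\bar b$ passes within $C_0$ of both $\bar a_i$ and $\bar b_i$.
\end{enumerate}
\end{defn}

We fix a uniform constant $C_0$ for which special paths always exist. To see that this is possible, note that the images of $\In_i$ and $\Out_i$ in $\Gamma_{u_i}$ are quasiconvex and have bounded projections to each other. Every geodesic between them passes near both projections. By Lemma~\ref{lem:coords}(3), we can choose each rung with both of its ends near the appropriate projections.

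The tail $a_j,b_j,\dots,b_m$ of a special path is a special path from $a_j$ to $y$. By Lemma~\ref{lem:coords}(1),
\begin{equation}\label{eq:special}
d_X(x,y)\preceq m+\sum_{i=0}^m\Bigl(d_{\Gamma_{u_i}}(\bar a_i,\bar b_i)+|h_{u_i}(a_i)-h_{u_i}(b_i)|\Bigr).
\end{equation}

\section{Quasi-isometric embedding of admissible groups into products of quasi-trees}\label{sec:embed}

Fix $n\ge\max_v\dim\partial H_v$. All graphs constructed in this section are obtained from $X$, or from some $X_v$, by adding edges.

\subsection{Trees of quasi-trees}
Apply Theorem~\ref{thm:rel} to one $H_v$ from each vertex orbit, where $\mathbb L$ consists of the geodesics with the same endpoints as the lines $\ell_{v,e}$. Transporting the result by $G$, we obtain quasi-trees $Y^0_v,\dots,Y^n_v$ for all $v$. If $n=0$, we take $Y_v^0=\Gamma_v$. This is a quasi-tree and satisfies all conclusions of Theorem~\ref{thm:rel}.

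We define $n+2$ quasi-trees with vertex set $X_v$.
\begin{itemize}
\item For $0\le c\le n$, two vertices $x\ne y$ are adjacent in $Q_v^c$ if $\bar x$ and $\bar y$ are equal or adjacent in $Y_v^c$. The natural map $Q_v^c\to Y_v^c$ is a quasi-isometry.
\item Two vertices $x\ne gx$, with $g\in G_v$, are adjacent in $R_v$ if $|\varphi_v(g)|\le C_1$. We take the uniform constant $C_1$ so large that $R_v$ contains all edges of $X_v$ and joins any two vertices whose heights differ by at most $1$. Then $h_v\colon R_v\to\R$ is a quasi-isometry.
\end{itemize}

{\bf Construction of the spaces $\mathcal C_c$, $\mathcal X_1$ and $\mathcal X_2$:} For $1\le c\le n$, let $\mathcal C_c$ be obtained from $X$ by adding the edges of all $Q_v^c$. Let $\mathcal V_1,\mathcal V_2$ be the two classes of the bipartition of $T$. Let $\mathcal X_1$ be obtained from $X$ by adding the edges of $Q_v^0$ for $v\in\mathcal V_1$, and of $R_w$ for $w\in\mathcal V_2$. Define $\mathcal X_2$ by exchanging the two classes. When one of these spaces is under discussion, we write $Q_u$ for its \emph{piece} over $u$, that is, for the chosen graph on $X_u$.

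\begin{lem}\label{lem:pieces}
In $\mathcal X_1$, the following hold for every edge $e=[u,u']$ of $T$.
\begin{enumerate}
\item There is a retraction $s_{u,e}\colon X_u\to X_{u,e}$ which is uniformly Lipschitz for the metric of $Q_u$. If $u\in\mathcal V_1$ and $e'\ne e$, then $s_{u,e}(X_{u,e'})$ is uniformly bounded in $Q_u$.
\item For $a,b\in X_{u,e}$, we have $d_{Q_u}(a,b)\sim d_{Q_{u'}}(a^e,b^e)$.
\item Let $a,b\in X_{u,e}$ and let $q$ lie on a $Q_u$-geodesic from $a$ to $b$. There is $x\in X_{u,e}$ near $q$ in $Q_u$ such that $x^e$ is near a $Q_{u'}$-geodesic from $a^e$ to $b^e$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $e=[v,w]$ with $v\in\mathcal V_1$. By Theorem~\ref{thm:rel}(3), the nearest point projection $\Gamma_v\to\ell_{v,e}$ is uniformly Lipschitz from $Y_v^0$ to the word metric. Let $s_{v,e}$ be a lift of this projection which fixes $X_{v,e}$. The set $X_{w,e}$ is $Z_w$-invariant, hence coarsely dense in $R_w$, so for $s_{w,e}$ we take a nearest point map. This proves (1).

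It also follows that the metrics of $Y_v^0$ and $\Gamma_v$ are comparable on $\ell_{v,e}$. Thus (2) follows from Lemma~\ref{lem:coords}(2).

For (3), take a sequence $a,za,\dots,z^ka,b$ with $z=z_w^{\pm1}$ and $z^ka$ near $b$ in $Q_u$. By (2), both this sequence and its image under $x\mapsto x^e$ are uniform quasi-geodesics. Now apply the Morse lemma in $Q_u$ and in $Q_{u'}$.
\end{proof}

\subsection{Coning off vertical paths}
The spaces $\mathcal X_i$ need not be quasi-trees, so we will cone off a family of paths in them. The next definition provides flexibility which is needed only in Section~\ref{sec:optimal}.

A \emph{turn} at $v$ is an ordered pair $(e,e')$ of distinct edges at $v$. A \emph{chain} in $X_v$ is a finite sequence in which any two consecutive terms either are adjacent in $Q_v^0$, or both lie in $X_{v,e'}$ for a specified edge $e'$. In the second case they form a \emph{jump along $e'$}.

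\begin{defn}\label{def:suff}
A $G$-invariant set of turns, called \emph{legal}, is \emph{sufficient} if the following holds, with distances and geodesics taken in $Q_v^0$. Let $a,b\in X_{v,e}$, and let $p$ lie on a geodesic from $a$ to $b$. Then every chain from $a$ to $b$ with no jump along $e$ has either
\begin{itemize}
\item a term near $p$, or
\item a jump along some $e'$, with $(e,e')$ legal, whose two terms are joined by a geodesic passing near $p$.
\end{itemize}
\end{defn}

The set of all turns is sufficient: replace the jumps by geodesics and apply Lemma~\ref{lem:bottle}. For the rest of this section, fix any sufficient set of legal turns.

A directed geodesic in $T$ is \emph{$i$-legal} if all of its turns at vertices of $\mathcal V_i$ are legal. A path in $\mathcal X_i$ is \emph{$K$-vertical} if it has at most $K$ edges in each piece, and its rungs lie, in order, over the edges of an $i$-legal geodesic.

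\begin{lem}\label{lem:vertical}
There is a uniform $K$ with the following property. Let $\alpha$ be a path in $\mathcal X_1$ whose endpoints $a,b$ lie in $X_u$. Let $p$ lie on a $Q_u$-geodesic from $a$ to $b$. Then there is a $K$-vertical path from $p$ to a vertex of $\alpha$.
\end{lem}

\begin{proof}
Let $C$ be an integer exceeding the constants of Lemma~\ref{lem:bottle} for all pieces, of Lemma~\ref{lem:pieces}(3), and of Definition~\ref{def:suff}. Put $K=3C$. We argue by induction on the length of $\alpha$, with two additional requirements on the vertical path.
\begin{enumerate}
\item[(a)] It has at most $2C$ edges in $Q_u$.
\item[(b)] Suppose that we are given an edge $e$ such that $a,b\in X_{u,e}$ and $\alpha$ contains no $e$-rung. Then the vertical path either stays in $X_u$ or leaves it along an edge $e'\ne e$. In the latter case $(e,e')$ is legal if $u\in\mathcal V_1$.
\end{enumerate}

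Cut $\alpha$ at its vertices in $X_u$. Each part is an edge of $Q_u$ or an excursion. Since $T$ is a tree, an excursion leaves and returns along rungs over the same edge. If we are in the situation of (b) and $u\in\mathcal V_1$, apply Definition~\ref{def:suff}, viewing excursions as jumps. In all other cases, replace the excursions by geodesics of $Q_u$ and apply Lemma~\ref{lem:bottle}.

There are two possible outcomes. The first is that a vertex of $\alpha$ in $X_u$ lies within $Q_u$-distance $C$ of $p$, and then we are done. The second is that there is an excursion along an edge $e'=[u,u']$, with endpoints $a',b'$, such that a $Q_u$-geodesic from $a'$ to $b'$ passes within $C$ of $p$. In the situation of (b), the edge $e'$ is as required there.

By Lemma~\ref{lem:pieces}(3), there is then a path from $p$ to a vertex $p'$ on a $Q_{u'}$-geodesic from $(a')^{e'}$ to $(b')^{e'}$. It consists of at most $2C$ edges of $Q_u$, one $e'$-rung, and at most $C$ edges of $Q_{u'}$. Deleting the first and last rungs of the excursion leaves a path which is shorter than $\alpha$ and contains no $e'$-rung. Apply the induction hypothesis to this path, the vertex $p'$ and the edge $e'$. By (a) and (b), the concatenation of the two paths so obtained is $K$-vertical, and it has the required properties.
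\end{proof}

Fix $K$ so that the lemma holds for both $\mathcal X_1$ and $\mathcal X_2$. Let $\mathcal B_i$ be the cone-off of $\mathcal X_i$ along all $K$-vertical paths. The pieces of $\mathcal B_i$ are, by definition, those of $\mathcal X_i$.

\begin{lem}\label{lem:three}
Each $\mathcal Y\in\{\mathcal B_1,\mathcal B_2,\mathcal C_1,\dots,\mathcal C_n\}$ has the following properties.
\begin{enumerate}
\item The inclusions $Q_u\to\mathcal Y$ are uniform quasi-isometric embeddings.
\item A path in $\mathcal Y$ which contains $a,b\in X_u$ passes near every vertex of every $Q_u$-geodesic from $a$ to $b$.
\item A path in $\mathcal Y$ from $x$ to $y$ passes near every corner of every special path from $x$ to $y$.
\end{enumerate}
\end{lem}

\begin{proof}
{\bf Case 1: $\mathcal Y=\mathcal C_c$.} By Theorem~\ref{thm:rel}(3), the sets $X_{u,e}$ are uniformly bounded in $Q_u$. Mapping the whole branch beyond each edge $e$ at $u$ to a point of $X_{u,e}$ gives a uniformly Lipschitz retraction onto $Q_u$. This proves (1). Successive visits of a path to $X_u$ are near each other in $Q_u$, so (2) follows from Lemma~\ref{lem:bottle}. A path from $x$ to $y$ contains an $e_i$-rung for every $i$, which gives (3).

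\smallskip
{\bf Case 2: $\mathcal Y=\mathcal B_1$}, the case of $\mathcal B_2$ being symmetric. Property (2) follows by expanding the path and applying Lemma~\ref{lem:vertical}.

For (3), expand the path and let $u_i\in\mathcal V_1$. The expanded path contains some $a\in\In_i$ and some $b\in\Out_i$. By Definition~\ref{def:special} and Theorem~\ref{thm:rel}(1), a $Q_{u_i}$-geodesic from $a$ to $b$ passes near $a_i$ and $b_i$. By (2), so does our path. Every other corner is $x$, is $y$, or is joined by a rung to a corner of this kind.

For (1), we construct a retraction $r\colon X\to X_u$. For each directed edge $e=[v,v']$, consider the map $X_v\to X_{v'}$ given by $x\mapsto s_{v,e}(x)^e$. By Lemma~\ref{lem:pieces}, it is uniformly Lipschitz from $Q_v$ to $Q_{v'}$. Define $r$ on $X_v$ by composing these maps along the geodesic from $v$ to $u$. Then $r$ takes the same value at both ends of each rung. It is uniformly Lipschitz on the pieces over the ball $B$ of radius $2$ about $u$.

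Consider a component of the subgraph of $T$ spanned by the vertices outside $B$. All geodesics from this component to $u$ end with the same three edges. One of the two turns between these edges is at a vertex of $\mathcal V_1$. By Lemma~\ref{lem:pieces}(1), the part of $X$ over the component has uniformly bounded image under $r$.

A vertical path has at most $5K$ edges in the pieces over $B$. Apart from rungs, the rest of it lies over at most two such components. So its image under $r$ is uniformly bounded. The same holds for each edge of $\mathcal X_1$, since an edge is a vertical path. Thus $r\colon\mathcal B_1\to Q_u$ is uniformly Lipschitz, and (1) follows.
\end{proof}

\subsection{Distance formula}

\begin{prop}\label{prop:embed}
The graphs $\mathcal B_1,\mathcal B_2,\mathcal C_1,\dots,\mathcal C_n$ are quasi-trees, and for all $x,y\in X$,
\begin{equation}\label{eq:dist}
d_X(x,y)\sim d_T(\rho(x),\rho(y))+d_{\mathcal B_1}(x,y)+d_{\mathcal B_2}(x,y)+\sum_{c=1}^nd_{\mathcal C_c}(x,y).
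\end{equation}
The group $G$ acts isometrically on the product of these $n+2$ quasi-trees, and the diagonal map from $X$ is equivariant. The subgroup preserving $\mathcal V_1$ acts diagonally.
\end{prop}

\begin{proof}
Let $\mathcal Y$ be one of these graphs, and take a special path from $x$ to $y$. Join $a_i$ to $b_i$ by a geodesic of $Q_{u_i}$, and join $b_{i-1}$ to $a_i$ by their rung. This gives a path $\gamma_{xy}$ in $\mathcal Y$. By Lemma~\ref{lem:three}(3), any path from $x$ to $y$ can be made to pass through all corners by inserting detours of uniformly bounded length. By Lemma~\ref{lem:three}(2), it then passes near every vertex of $\gamma_{xy}$. So $\mathcal Y$ is a quasi-tree, by Lemma~\ref{lem:bottle}.

Now apply Lemma~\ref{lem:three}(3) to a $\mathcal Y$-geodesic from $a_i$ to $y$. For $i<m$ and a uniform $C$, it gives
\[
d_{\mathcal Y}(a_i,y)\ge d_{\mathcal Y}(a_i,b_i)+d_{\mathcal Y}(a_{i+1},y)-C .
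\]
Summing over $i$ and using Lemma~\ref{lem:three}(1), we obtain
\begin{equation}\label{eq:sum}
\sum_{i=0}^md_{Q_{u_i}}(a_i,b_i)\preceq d_{\mathcal Y}(x,y)+m .
\end{equation}
As $\mathcal Y$ ranges over the $n+2$ graphs, its piece over $u$ ranges over $R_u,Q_u^0,\dots,Q_u^n$. So \eqref{eq:special}, Theorem~\ref{thm:rel}(2) and \eqref{eq:sum} give the inequality $\preceq$ in \eqref{eq:dist}. The reverse inequality holds because each term on the right is at most $d_X(x,y)$.

Every $g\in G$ is an automorphism of each $\mathcal C_c$. If $g$ preserves $\mathcal V_1$, it is an automorphism of each $\mathcal B_i$. Otherwise it gives isomorphisms $\mathcal B_1\to\mathcal B_2$ and $\mathcal B_2\to\mathcal B_1$, and we let it act on $\mathcal B_1\times\mathcal B_2$ by $(x_1,x_2)\mapsto(gx_2,gx_1)$.
\end{proof}

\begin{cor}\label{cor:n}
If $n\ge1$, then $G$ acts on a product of $n+2$ quasi-trees with quasi-isometrically embedded orbits, and a subgroup of index at most $2$ acts diagonally.
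\end{cor}

\begin{proof}
Declare all turns legal. Since $d_T(\rho(x),\rho(y))\le d_{\mathcal C_1}(x,y)$, the first term on the right of \eqref{eq:dist} can be omitted.
\end{proof}

\section{Proper action on a product of the least number of quasi-trees}\label{sec:optimal}

Until the final subsection we assume that $\dim\partial H_v=0$ for every $v$. We must decide between two and three factors.

For a clopen set $U\subset\partial H_v$, let $\Cut(U)$ be the set of edges $e$ at $v$ such that exactly one endpoint of $\ell_{v,e}$ lies in $U$. Writing $\triangle$ for symmetric difference, we have $\Cut(U\triangle U')=\Cut(U)\triangle\Cut(U')$.

Extend the indicator function of $U$ to a continuous function $\chi_U\colon\Gamma_v^{(0)}\cup\partial H_v\to\{0,1\}$. For every $r$, uniform continuity shows that only finitely many pairs of vertices at distance at most $r$ have different values. Hence $\chi_U$ is constant on all but finitely many lines. In particular, $\Cut(U)$ is finite.

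\begin{defn}
An \emph{obstruction} is a non-empty $G$-invariant set $\mathcal E$ of edges of $T$ such that $|\Cut(U)\cap\mathcal E|\ne1$ for every vertex $v$ and every clopen set $U\subset\partial H_v$.
\end{defn}

\subsection{The obstructed case}

\begin{prop}\label{prop:obstructed}
The group $G$ acts properly and cocompactly on a contractible polyhedron $E$ such that $H^3_c(E;\F_2)\ne0$ if there is an obstruction. In that case $\asdim G\ge3$.
\end{prop}

\begin{proof}
Let $H_v$ act properly and cocompactly on a locally finite tree $\Theta_v$. Since $H_v$ is virtually free, $G_v$ has a finite index subgroup which is the direct product of $Z_v$ and a free group. The transfer gives a homomorphism $G_v\to\R$ which is non-zero on $Z_v$. So $G_v$ acts properly and cocompactly on the \emph{block} $\Theta_v\times\R$.

For $e=[v,w]$, the group $G_e$ preserves the product of $\R$ with the axis of $z_w$ in $\Theta_v$. Being abelian, it acts on this plane as a lattice of translations. The two planes associated to $e$ are therefore $G_e$-equivariantly affinely isomorphic. Join them by a slab $\R^2\times[0,1]$. Making all choices equivariantly, we obtain a tree of contractible spaces $E$. It is a contractible, locally finite polyhedron with an invariant length metric, and the action of $G$ is proper and cocompact.

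Let $A\subset E$ be the union of the blocks. With $\F_2$ coefficients there is an exact sequence
\[
H^2_c(A)\longrightarrow H^3_c(E\setminus A)\longrightarrow H^3_c(E).
\]
The middle group has one basis vector for each slab, so we identify it with the space of finite sets of edges of $T$. The first group is $\bigoplus_vH^1_c(\Theta_v)$, and is spanned by the classes of edges of the trees $\Theta_v$. The first map is given by restriction to the planes. It thus sends the class of an edge of $\Theta_v$ to $\Cut(U)$, where $U$ is the set of ends on one side of that edge. So every element of its image is a finite sum $\sum_v\Cut(U_v)$ over distinct vertices $v$.

Let $\mathcal E$ be an obstruction. We show that no single edge $e\in\mathcal E$ is such a sum. Suppose otherwise. Intersect all terms with $\mathcal E$ and discard the empty ones. Each remaining term is a set of at least two edges at its vertex $v$. Their union is a finite non-empty forest, and none of these vertices $v$ is a leaf of it. Hence every edge containing a leaf occurs in exactly one term, and survives in the sum. Each component of the forest has at least two edges, and therefore at least two edges containing a leaf. This is a contradiction. Thus $H^3_c(E;\F_2)\ne0$, and Lemma~\ref{lem:cohom} applies.
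\end{proof}

\subsection{The unobstructed case}
Suppose now that there is no obstruction. We rank and orient the edges of $T$, one orbit at a time. At each stage the set $\mathcal E$ of unranked edges is not an obstruction. So, unless $\mathcal E$ is empty, there is a clopen set $U$ in some $\partial H_v$ with $\Cut(U)\cap\mathcal E=\{e\}$. Give the orbit of $e$ the next rank, orient $e$ towards $v$, and extend this orientation equivariantly. At the end we have the following property.
\begin{enumerate}
\item[($\dagger$)] If $e$ points to $v$, there is a clopen set $U_e\subset\partial H_v$ such that $e\in\Cut(U_e)$ and all other edges of $\Cut(U_e)$ have rank less than $\rk e$.
\end{enumerate}

Declare a turn $(e,e')$ at $v$ to be \emph{legal} if both of the following hold:
\begin{itemize}
\item $e'$ points away from $v$;
\item either $e$ points away from $v$, or $\rk e'<\rk e$.
\end{itemize}
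We apply Section~\ref{sec:embed} with $n=0$, so that $Y_v^0=\Gamma_v$.

\begin{lem}\label{lem:legal}
This set of legal turns is sufficient.
\end{lem}

\begin{proof}
Fix an edge $e$ at a vertex $v$. There are finitely many orbits of such pairs, so our constants may depend on $(v,e)$.

\smallskip
{\bf Step 1:} There is a clopen set $U\subset\partial H_v$ such that $e\in\Cut(U)$ and $(e,e')$ is legal for every other $e'\in\Cut(U)$.

If $e$ points to $v$, start with $U=U_e$. Otherwise, start with any $U$ such that $e\in\Cut(U)$. Suppose that some edges of $\Cut(U)\setminus\{e\}$ point to $v$, and let $e'$ be one of the largest rank among them. The $G_{e'}$-orbit of $e$ is infinite by Definition~\ref{def:adm}(2), while $\Cut(U_{e'})$ is finite. So there is $g\in G_{e'}$ with $e\notin\Cut(gU_{e'})$. Replace $U$ by $U\triangle gU_{e'}$.

By ($\dagger$), this operation removes $e'$ from $\Cut(U)$, keeps $e$, and otherwise affects only edges of rank less than $\rk e'$. The process therefore terminates. At the end, every edge of $\Cut(U)\setminus\{e\}$ points away from $v$. If $e$ points to $v$, then all of these edges have rank less than $\rk e$ throughout the process. This completes Step~1.

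\smallskip
{\bf Step 2:} Verifying Definition~\ref{def:suff}.

Let $\chi=\chi_U$. If $e'\notin\Cut(U)$, then $\chi$ is constant on $\ell_{v,e'}$ outside a finite set. Also, $\chi$ is constant on all but finitely many lines. So there is a finite set $A\subset\Gamma_v$ with two properties. It contains the endpoints of all edges along which $\chi$ changes, and $\chi$ is constant on $\ell_{v,e'}\setminus A$ for every $e'\notin\Cut(U)$.

Let $a,b,p$ and a chain be as in Definition~\ref{def:suff}. The point $\bar p$ is near $\ell_{v,e}$. After applying an element of $G_e$, we may assume that $\bar p$ lies in a fixed finite set. Then all points of $A$ are near $\bar p$. If $a$ or $b$ is near $p$, we are done. Otherwise $\bar a$ and $\bar b$ lie far out towards opposite ends of $\ell_{v,e}$. Since $e\in\Cut(U)$, we get $\chi(\bar a)\ne\chi(\bar b)$.

So $\chi$ takes different values on the images of two consecutive terms of the chain. If these terms are adjacent, or form a jump along an edge $e'\notin\Cut(U)$, then one of them maps into $A$ and is near $p$. Otherwise they form a jump along an edge $e'\in\Cut(U)\setminus\{e\}$. Then $(e,e')$ is legal. The image of a geodesic between the two terms meets $A$, so this geodesic passes near $p$.
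\end{proof}

\begin{prop}\label{prop:two}
If there is no obstruction, then the diagonal map $X\to\mathcal B_1\times\mathcal B_2$ is an equivariant quasi-isometric embedding into a product of two quasi-trees.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:legal} and Proposition~\ref{prop:embed}, it suffices to show that
\[
d_T(\rho(x),\rho(y))\preceq d_{\mathcal B_1}(x,y)+d_{\mathcal B_2}(x,y).
\]
The ends of an edge of $\mathcal B_i$ map to the ends of a geodesic in $T$ which is $i$-legal in one of its directions. Take geodesics from $x$ to $y$ in $\mathcal B_1$ and in $\mathcal B_2$. Map their vertices to $T$, and project them to $[\rho(x),\rho(y)]$. The projections divide this segment into at most $d_{\mathcal B_1}(x,y)+d_{\mathcal B_2}(x,y)$ intervals. Each interval is $1$-legal in some direction and $2$-legal in some direction. Let $\epsilon_1,\dots,\epsilon_k$ be the edges of one interval, listed in a direction in which it is $1$-legal. We bound $k$.

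Suppose that the interval is $2$-legal in the same direction. Then all of its turns are legal, so $\epsilon_2,\dots,\epsilon_k$ point forward. It follows that $\rk\epsilon_2>\dots>\rk\epsilon_k$. Hence $k-1$ is at most the number of edge orbits.

Suppose that it is $2$-legal in the opposite direction. If $k\ge4$, some $\epsilon_j$ with $1<j<k$ runs from a vertex $v\in\mathcal V_1$ to a vertex $w\in\mathcal V_2$. The turn $(\epsilon_{j-1},\epsilon_j)$ at $v$ and the turn $(\epsilon_{j+1},\epsilon_j)$ at $w$ are both legal. So $\epsilon_j$ points away from both $v$ and $w$, which is impossible. Hence $k\le3$.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $G$ be any admissible group and let $d=\max_v\dim\partial H_v$. By Lemma~\ref{lem:coords}(1), $G_v$ is quasi-isometric to $H_v\times\Z$. Hence \eqref{eq:lower} gives $\asdim G\ge d+2$.

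If $d\ge1$, Corollary~\ref{cor:n} with $n=d$ gives the required action on $d+2$ quasi-trees. If $d=0$ and there is an obstruction, Corollary~\ref{cor:n} with $n=1$ gives an action on three quasi-trees, and $\asdim G\ge3$ by Proposition~\ref{prop:obstructed}. If $d=0$ and there is no obstruction, Proposition~\ref{prop:two} gives an action on two quasi-trees.

In each case the number of factors is at most $\asdim G$. It is also at least $\asdim G$, since $G$ embeds quasi-isometrically in the product. The subgroup preserving $\mathcal V_1$ has index at most $2$ and acts diagonally.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gm}]
After passing to a finite cover, every Seifert piece of the manifold $M$ is the product of a circle and a compact surface of negative Euler characteristic with boundary \cite{KL}. Then $G=\pi_1M$ is admissible and torsion-free, and all $H_v$ are free. Since $M$ is aspherical and has non-empty boundary, $G$ has a finite $2$-dimensional classifying space. Its universal cover is properly homotopy equivalent to the space $E$ of Proposition~\ref{prop:obstructed}. So $H^3_c(E;\F_2)=0$, and there is no obstruction. Now apply Proposition~\ref{prop:two}, and replace each quasi-tree by a tree quasi-isometric to it.
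\end{proof}

\end{document}
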